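# DNF formulas are efficiently learnable and tolerantly testable with relative error

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that $s$-term DNF formulas can be learned with *relative error* $\varepsilon$ in time $\mathrm{poly}(n,s,1/\varepsilon)$, from random satisfying assignments and membership queries. The previous best bound, which needs no queries, was $n^{O(\log(s/\varepsilon))}$. We also show that the relative distance from an *arbitrary* Boolean function to the nearest $s$-term DNF can be estimated with $\mathrm{poly}(s,1/\varepsilon)$ oracle calls. This strengthens the testing theorem of Chen, Pires, Pitassi and Servedio to fully tolerant testing. Finally, DNFs can be learned *agnostically* with relative error, in polynomial time for every constant $\varepsilon$.

The three results rest on a Goldreich–Levin theorem for subcubes. Given any set, however sparse, it approximately recovers the free variables of every subcube that correlates with the set. The number of oracle calls it uses is independent of the dimension.

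## 1 Introduction

DNF formulas are well understood under the uniform distribution with membership queries. They can be learned in polynomial time [Jac97] and tested with a number of queries independent of the dimension [DLM+07]. For constant accuracy, they can be learned agnostically in polynomial time [Ghe26]. These results measure error as a fraction of all $2^n$ inputs, so they can ignore terms of more than logarithmic width. They say nothing about a formula whose terms are all wide.

The *relative-error* model [DDS15, CDH+25] removes this limitation. The distance from $f:\{0,1\}^n\to\{0,1\}$ to $g$ is

$$\mathrm{reldist}(f,g)=\frac{|f^{-1}(1)\,\triangle\, g^{-1}(1)|}{|f^{-1}(1)|}.$$

An algorithm may call a membership oracle $\mathrm{MQ}(f)$ and an oracle $\mathrm{SAMP}(f)$ that returns a uniform satisfying assignment. We always assume $f\not\equiv0$.

Chen, Pires, Pitassi and Servedio [CPPS26] proved that $\mathrm{poly}(s,1/\varepsilon)$ calls suffice to distinguish $s$-term DNFs from functions at relative distance $\varepsilon$ from every such DNF. Their tester does not output an approximation to $f$, and it is only guaranteed to accept functions that are exactly $s$-term DNFs. This leaves two basic questions. Can a sparse DNF be learned efficiently? And can anything be done when $f$ is only close to a DNF?

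### 1.1 Our Main Results: Learning and Tolerant Testing of DNFs

We answer both questions. Below, $0<\varepsilon\le1/2$, all algorithms have access to $\mathrm{MQ}(f)$ and $\mathrm{SAMP}(f)$, and all succeed with probability at least $0.9$.

**Theorem 1 (Learning).** *There is a $\mathrm{poly}(n,s,1/\varepsilon)$-time algorithm that, for any $s$-term DNF $f$, outputs a circuit $h$ with $\mathrm{reldist}(f,h)\le\varepsilon$. It also outputs an expected polynomial-time sampler whose distribution is within total variation distance $\varepsilon$ of uniform on $f^{-1}(1)$.*

For an arbitrary $f$, let $\mathrm{opt}_s(f)$ be the minimum of $\mathrm{reldist}(f,g)$ over DNFs $g$ with at most $s$ terms.

**Theorem 2 (Distance estimation).** *There is an algorithm that makes $\mathrm{poly}(s,1/\varepsilon)$ calls and, for any $f$, estimates $\mathrm{opt}_s(f)$ to within $\pm\varepsilon$. With $\mathrm{poly}(s,1/\varepsilon,\log n)$ calls it also outputs an $s$-term DNF $g$ with $\mathrm{reldist}(f,g)\le \mathrm{opt}_s(f)+\varepsilon$.*

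Thus, for any $\varepsilon_1<\varepsilon_2$, one can distinguish $\mathrm{opt}_s(f)\le\varepsilon_1$ from $\mathrm{opt}_s(f)\ge\varepsilon_2$ with $\mathrm{poly}(s,1/(\varepsilon_2-\varepsilon_1))$ calls. The main theorem of [CPPS26] is the case $\varepsilon_1=0$. We know of no earlier dimension-free estimator of relative distance, even for conjunctions. Theorem 2 bounds only the number of calls; its running time is exponential in $\mathrm{poly}(s/\varepsilon)$.

**Theorem 3 (Agnostic learning).** *Let $\lambda=\lceil\log(2s/\varepsilon)\rceil$. There is an algorithm that, for any $f$, outputs a circuit $h$ with $\mathrm{reldist}(f,h)\le\mathrm{opt}_s(f)+\varepsilon$ in time*

$$\mathrm{poly}(n)\cdot 2^{O\left(\lambda\left(1+\frac{\log(1/\varepsilon)}{\log(2\lambda)}\right)\right)}.\tag{1}$$

The bound (1) is polynomial when $\varepsilon$ is constant or inverse-polylogarithmic in $s$. It matches the bound that Gheorghiu [Ghe26] recently obtained for additive error, and his algorithm is a subroutine of ours. Theorems 1 and 2 do not depend on that work. We have not optimized the degrees of our polynomials, which are large.

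### 1.2 Background and Related Work

**Relative-error learning.** De, Diakonikolas and Servedio [DDS15] learn DNFs from $\mathrm{SAMP}(f)$ alone in time $n^{O(\log(s/\varepsilon))}$. We follow their strategy of first finding a set in which $f$ is dense. As they observe, an algorithm of this kind without queries would also learn DNFs from uniform random examples. Removing the queries from Theorem 1 would therefore settle a well-known open problem. In the distribution-free setting, [ANPS25] use queries to find a term of a DNF in quasipolynomial time.

**Relative-error testing.** Besides DNFs, the model has been studied for monotonicity [CDH+25], conjunctions and decision lists [CPPS25a], juntas [CPPS25b] and halfspaces [CDH+26]. From [CPPS26] we take two ideas: examining the subcube spanned by two samples, and grouping terms that share a long common part.

**Finding correlated structure.** Goldreich and Levin [GL89] find the parities that correlate with a function. Algorithmic polynomial Freiman–Ruzsa theorems [CBA+26, ADGG26] use the same two oracles as we do to find a subspace approximating a set of small doubling, at a cost that grows with $n$. Our decoding theorem concerns coordinate subspaces, assumes nothing about the set, and makes a number of calls independent of $n$.

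**Other techniques.** Estimating influences of random blocks comes from [FKRSS04]. Reading variables without knowing their names comes from [DLM+07], and was developed for tolerant testing in [DMN19, ITW21]. The proof of Theorem 3 adapts the Cartesian grid and line reconstruction of [Ghe26] and the projected gradient method of [GKK08].

## 2 Technical Overview

### 2.1 High-level ideas

Let $A=f^{-1}(1)$. A term matters only if it is not much larger than $A$ and contains a noticeable fraction of $A$. We call its set $R$ of free variables a *heavy direction*. It is enough to find $R$ up to logarithmically many coordinates, because samples then supply the fixed values.

Let $\mathbf S$ be the Fourier spectral sample of $f$. For any explicit set $D$, the probability that $\mathbf S$ misses $D$ can be estimated, however sparse $f$ is: rerandomize the coordinates of a sample that lie in $D$, and query the result.

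Now let $D$ be the set where two samples from the term differ. It behaves like a random half of $R$, so once we condition $\mathbf S$ to miss $D$, it has few elements in $R$. Hypercontractivity gives a converse: all but logarithmically many coordinates *outside* $R$ still appear in $\mathbf S$ with constant probability. Otherwise $A$ would be dense in subcubes much larger than itself. Thresholding the conditional marginals of $\mathbf S$ therefore approximates $R$.

### 2.2 Removing the dependence on the dimension

We cannot estimate $n$ marginals, so we represent a direction by a procedure that decides whether a given set lies inside it. The difficulty is soundness: after an unlucky choice of $D$, the procedure might not correspond to any set. We therefore build a second procedure from the first and certify it by an entropy argument.

### 2.3 Using the directions

For Theorem 1, we run Jackson's algorithm in polynomially many subcubes. For Theorem 2, we group the directions, read the influential variables of each group implicitly, and search over all DNFs on those variables.

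For Theorem 3, running an additive-error learner in each subcube would require accuracy $1/\mathrm{poly}(s)$, for which no polynomial-time algorithm is known. Instead we fix half of the variables, so that the relevant subcubes become nearly parallel. We then amplify density by taking an OR of independent copies.

## 3 Preliminaries

### 3.1 Notation

Logarithms are base two. We identify a Boolean function with its set of satisfying assignments, and a subset of $[n]$ with its indicator vector. Thus $x+y$ is the set where $x$ and $y$ differ. Put $A=f^{-1}(1)$ and $\mu=|A|/2^n$. For $R\subseteq[n]$, let $V_R=\{v:v\subseteq R\}$. A term is a subcube $z+V_R$, and $R$ is its *direction*.

Define

$$\mathrm{gain}(g)=\frac{2|A\cap g|-|g|}{|A|}=1-\mathrm{reldist}(f,g).$$

Fix an optimal $s$-term DNF $g^*$ and let $G^*=\mathrm{gain}(g^*)$. The empty DNF has gain zero, so $G^*\in[0,1]$ and $|g^*|\le2|A|$. We prove Theorems 1–3 with error $O(\varepsilon)$; rescaling $\varepsilon$ gives the stated bounds.

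### 3.2 The spectral sample and heavy directions

Let $\Pr[\mathbf S=S]=\hat f(S)^2/\mu$. These probabilities sum to one, and each is at most $\mu$. Define

$$q(R)=\Pr_{x\sim A,\ v\sim V_R}[x+v\in A],\qquad c(R)=\Pr_{x,y\sim A}[x+y\subseteq R].$$

Averaging over $V_R$ deletes exactly the Fourier characters that meet $R$. Also, $q$ and $c$ count the same pairs of points of $A$. Hence

$$q(R)=\Pr[\mathbf S\cap R=\emptyset],\qquad c(R)=q(R)\,\frac{2^{|R|}}{|A|}.\tag{2}$$

In particular, $q$ is positive and nonincreasing. Let $\mathbf S_D$ be $\mathbf S$ conditioned on $\mathbf S\cap D=\emptyset$, and put

$$\Phi_D(W)=\Pr[\mathbf S_D\cap W\ne\emptyset]=1-\frac{q(D\cup W)}{q(D)}.$$

Writing $\Phi_D(i)$ for $\Phi_D(\{i\})$, we have

$$\max_{i\in W}\Phi_D(i)\le\Phi_D(W)\le\sum_{i\in W}\Phi_D(i).\tag{3}$$

For explicit sets, $q$ can be estimated by sampling. So if $q(D)\ge\delta$, we can estimate $\Phi_D(W)$ to within $\eta$, with failure probability $\gamma$, using $\mathrm{poly}(1/\delta,1/\eta)\log(1/\gamma)$ calls.

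**Definition 3.1.** A set $R$ is *$\delta$-heavy* if $q(R)\ge\delta$ and $c(R)\ge\delta$.

By (2), a $\delta$-heavy set satisfies $\delta\le2^{|R|}/|A|\le1/\delta$. Throughout, $\delta\le1/4$ and $\ell=\log(1/\delta)$.

**Lemma 3.2.** *If a subcube $T$ satisfies $|T|\le2|A|$ and $|A\cap T|\ge\alpha|A|$, then its direction $R$ is $(\alpha^2/4)$-heavy.*

*Proof.* At least $\alpha^2|A|^2$ pairs $(x,y)\in A^2$ have $x+y\subseteq R$. Divide by $|A||T|$ to bound $q(R)$, and by $|A|^2$ to bound $c(R)$. ∎

**Lemma 3.3.** *There is a family of at most $2/\delta$ sets, each $\delta$-heavy, such that every $\delta$-heavy set differs from one of them in at most $8\ell$ coordinates.*

*Proof.* Take a maximal family of $\delta$-heavy sets with pairwise symmetric differences larger than $8\ell$. For two members $R,R'$, one of $R\setminus R'$ and $R'\setminus R$ has more than $4\ell$ elements, so $c(R\cap R')\le\delta^3$ by (2). If there were $t=\lceil2/\delta\rceil$ members, the union of their events $\{x+y\subseteq R\}$ would have probability at least $t\delta-t^2\delta^3/2>1$. ∎

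### 3.3 Random partitions

A random partition assigns each coordinate independently to a uniform block.

**Lemma 3.4.** *Let weights $w_i\ge0$ have sum at most $\Lambda$, and partition the coordinates randomly into $N$ blocks. With probability at least $1-\Lambda^2/(N\tau^2)$, every nonempty subset $W$ of a block satisfies $\sum_{i\in W}w_i\le\max_{i\in W}w_i+\tau$.*

*Proof.* Let $Z$ be the sum of $w_iw_j$ over ordered pairs $i\ne j$ in a common block. Then $\mathbb E Z\le\Lambda^2/N$. If $W$ has total weight $a$ and maximum weight $b$, then $(a-b)^2\le a^2-ab\le a^2-\sum_{i\in W}w_i^2\le Z$. Apply Markov's inequality. ∎

## 4 The structure of heavy directions

### 4.1 Two samples determine a direction

We use the small-set expansion theorem [O'D14, Section 9.5]: a $\{0,1\}$-valued function $h$ of mean $p$ satisfies $\sum_S2^{-|S|}\hat h(S)^2\le p^{4/3}$.

**Lemma 4.1.** *For every $W\subseteq[n]$, we have $q(W)\ge\big(\mathbb E\,2^{-|\mathbf S\cap W|}\big)^3$.*

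*Proof.* For an assignment $a$ to the coordinates outside $W$, let $f_a$ be the restriction of $f$ and let $p_a$ be its mean. Then $\mathbb E_a p_a=\mu$ and $\mathbb E_ap_a^2=\mu q(W)$. Parseval's identity in $a$, small-set expansion and Hölder's inequality give

$$\mu\,\mathbb E\,2^{-|\mathbf S\cap W|}=\mathbb E_a\sum_{S\subseteq W}2^{-|S|}\widehat{f_a}(S)^2\le\mathbb E_ap_a^{4/3}\le(\mathbb E_ap_a)^{2/3}(\mathbb E_ap_a^2)^{1/3}=\mu\,q(W)^{1/3}.\qquad∎$$

**Lemma 4.2.** *Let $R^*$ be $\delta$-heavy, and let $D=x+y$ for independent $x,y\sim A$. Put*

$$W^-=\{i:\Phi_D(i)\le1/12\},\qquad W^+=R^*\cup\{i:\Phi_D(i)\le1/6\}.$$

*With probability at least $\delta/2$, all of the following hold:*

1. *$q(D)\ge\delta$ and $\sum_{i\in W^+}\Phi_D(i)\le8\ell$.*
2. *$|W^+\setminus R^*|\le26\ell$ and $q(W^+)\ge\delta^{25}$.*
3. *$|R^*\setminus W^-|\le36\ell$ and $c(W^-)\ge\delta^{37}$.*

*Proof.* Condition on $D\subseteq R^*$, which has probability at least $\delta$. Then $q(D)\ge q(R^*)\ge\delta$. Before conditioning, each value of $D$ had probability at most $1/|A|$. By (2), it now has probability at most $2^{-|R^*|}/\delta$.

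The quantity

$$Z(D)=\mathbb E_{\mathbf S}\big[\mathbf 1[\mathbf S\cap D=\emptyset]\;2^{|\mathbf S\cap R^*|}\big]$$

has mean exactly one when $D$ is a uniform subset of $R^*$. Under our distribution its mean is therefore at most $1/\delta$, and $Z(D)\le2/\delta$ with probability at least $1/2$. Fix such a $D$. Then $\mathbb E\,2^{|\mathbf S_D\cap R^*|}\le2/\delta^2$, so Jensen's inequality gives

$$\sum_{i\in R^*}\Phi_D(i)=\mathbb E|\mathbf S_D\cap R^*|\le3\ell.\tag{4}$$

Let $t=|W^+\setminus R^*|$, so that $\mathbb E|\mathbf S_D\cap W^+|\le3\ell+t/6$. By (2), Lemma 4.1 and Jensen's inequality,

$$2^{\ell-t}\ge\frac{|A|}{2^{|W^+|}}\ge q(W^+)\ge\big(q(D)\,2^{-3\ell-t/6}\big)^3\ge2^{-12\ell-t/2}.$$

Thus $t\le26\ell$, which gives items 1 and 2. By (4), at most $36\ell$ coordinates of $R^*$ lie outside $W^-$. Finally, (2) and the monotonicity of $q$ give $c(W^-)\ge c(W^-\cap R^*)\ge2^{-36\ell}c(R^*)$. ∎

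### 4.2 Certifying a direction

The next lemma does not assume that any heavy direction exists.

**Lemma 4.3.** *Let $K\ge2$ and $\kappa=\log K$. Let $\nu$ be a distribution on subsets of $[n]$, and put $R^\circ=\{i:\Pr_{u\sim\nu}[i\in u]\ge1/40\}$. Suppose that $\nu$ and a set $D$ satisfy:*

- *(a) $\nu(u)\le K/|A|$ for every $u$;*
- *(b) $q(D)\ge1/K$;*
- *(c) $\mathbb E_{u\sim\nu}\Phi_D(u)\le1/50$;*
- *(d) $\Phi_D(R^\circ)<1/20$.*

*Then $I=\{i\notin R^\circ:\Phi_D(i)<1/20\}$ has at most $20\kappa$ elements, and $|R^\circ|\ge\log|A|-8\kappa$.*

*Proof.* Let $F=\{i:\Phi_D(i)\ge1/20\}$. By (d), the sets $R^\circ,I,F$ partition $[n]$.

By (c) and (3), $u$ meets $F$ with probability at most $2/5$. Conditioned on missing $F$, it has point probabilities at most $2K/|A|$ and marginals at most $1/20$ on $I$. The binary entropy of $1/20$ is below $0.29$, so subadditivity of entropy gives

$$\log|A|-\kappa-1\le|R^\circ|+0.29|I|.\tag{5}$$

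Similarly, $\mathbf S_D$ conditioned on missing $R^\circ$ has point probabilities at most $2K\mu$ and marginals at most $1/10$ on $I$. Hence

$$n-\log|A|-\kappa-1\le|F|+0.47|I|.$$

Adding the two inequalities gives $0.24|I|\le2\kappa+2$, so $|I|\le20\kappa$. Substituting into (5) bounds $|R^\circ|$. ∎

## 5 Main algorithm and its analysis

### 5.1 The procedure Find-Directions

**Definition 5.1.** A *handle* for $R\subseteq[n]$ is a pair of randomized procedures, each taking an error parameter $\gamma$.

- **Subset**$(W)$ decides whether $W\subseteq R$. On every input $W$, it errs with probability at most $\gamma$.
- **Cover** outputs an explicit set $\tilde R$. It satisfies $\Pr[\tilde R\not\subseteq R]\le\gamma$, and $\Pr[i\notin\tilde R]\le\gamma$ for each $i\in R$.

The following is our Goldreich–Levin theorem for subcubes. We prove it in Section 6.

**Theorem 4.** *Given any $f$ and $\delta\le1/4$, the procedure* **Find-Directions** *makes $\mathrm{poly}(1/\delta)$ calls. With probability at least $0.99$, it returns handles for sets $R_1,\dots,R_m$, with $m=O(\ell/\delta)$, such that:*

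1. *Every $R_j$ is $\delta^{400}$-heavy.*
2. *Every $\delta$-heavy set $R$ satisfies $|R\triangle R_j|\le2000\ell$ for some $j$.*

*Each use of a handle makes $\mathrm{poly}(1/\delta,\log(1/\gamma))$ calls. The running times obey the same bounds multiplied by $\mathrm{poly}(n)$.*

In all applications we take

$$\alpha=\varepsilon/s,\qquad\delta=\alpha^2/4,\qquad L=\lceil2000\ell\rceil.$$

Call a term $T$ of $g^*$ *significant* if $|A\cap T|\ge\alpha|A|$. By Lemma 3.2, its direction differs from some $R_j$ in at most $L$ coordinates. Also, $\big||R_j|-\log|A|\big|\le L$ for every $j$.

### 5.2 Proof of Theorem 1 assuming Theorem 4

**Lemma 5.2.** *For some $B=\mathrm{poly}(s/\varepsilon)$ and any $f$, the following can be done in time $\mathrm{poly}(n,s/\varepsilon)$ with probability at least $0.95$. We find a list $\mathcal K$ of at most $B$ explicit subcubes, each of size at most $B|A|$, whose union $U$ satisfies $|(A\cap g^*)\setminus U|\le\varepsilon|A|$.*

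*Proof.* Run Find-Directions. Recover every $R_j$ explicitly by calling Cover with $\gamma=1/(100m(n+1))$.

Call a coset of $V_{R_j}$ *popular* if it contains at least $\alpha2^{-L}|A|$ points of $A$. There are at most $m2^L/\alpha$ popular cosets in all, so $\mathrm{poly}(s/\varepsilon)$ samples hit each of them with probability $0.99$. Let $\mathcal K$ consist of $z+V_{R_j}$ for all these samples $z$ and all $j$. Each of these subcubes has size at most $2^L|A|$.

A significant term meets at most $2^L$ cosets of some $V_{R_j}$. So at most $\alpha|A|$ of its points in $A$ lie in unpopular cosets of that subspace. Any other term has at most $\alpha|A|$ points in $A$ altogether. Sum over the terms. ∎

*Proof of Theorem 1.* Here $g^*=f$. Jackson's algorithm [Jac97] uses membership queries to learn an $s$-term DNF under the uniform distribution, with error and failure probability at most $\beta$, in time $\mathrm{poly}(n,s,1/\beta)$. Run it on the restriction of $f$ to each $C\in\mathcal K$, with $\beta=\varepsilon/(100B^2)$, to get hypotheses $h_C$. Output

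$$h=\bigvee_{C\in\mathcal K}(C\wedge h_C).$$

Every error of $h$ either lies in $A\setminus U$ or is an error of some $h_C$ in $C$. So $|A\triangle h|\le\varepsilon|A|+B^2\beta|A|\le2\varepsilon|A|$.

To sample, use the Karp–Luby method [KL83]. Choose $C\in\mathcal K$ with probability proportional to $|C|$, and choose $x\sim C$. Accept if $h(x)=1$ and $C$ is the first subcube containing $x$. An accepted point is uniform on $h$, and the acceptance probability is at least $|h|/(B^2|A|)$. The total variation distance between the uniform distributions on $h$ and on $A$ is at most $\mathrm{reldist}(f,h)$. ∎

## 6 Creating handles: Find-Directions and the proof of Theorem 4

### 6.1 The procedure

Set $K=\delta^{-40}$, $\kappa=40\ell$, $\eta=K^{-3}$ and $M=\lceil10^5\ell\rceil$. Find-Directions runs the following trial $\lceil(10/\delta)\ln(1000/\delta)\rceil$ times. It returns the handles of the trials that do not abort.

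> **Algorithm 1: one trial.**
>
> 1. Draw $x,y\sim A$ and set $D=x+y$. Partition $[n]$ randomly into $\lceil2(192\ell)^2\rceil$ blocks.
> 2. Define a randomized *filter*. Given $u$, it estimates $\Phi_D(u\cap X)$ for each block $X$, and accepts if all estimates are at most $0.15$. It uses enough samples that, if $q(D)\ge\delta$, all estimates are within $0.01$ except with probability $\eta$.
> 3. Estimate to within $1/K$ the probability that the filter accepts $x'+y'$, for fresh $x',y'\sim A$. Abort if the estimate is below $2/K$. Let $\nu$ be the distribution of $x'+y'$ conditioned on acceptance.
> 4. Choose $t\sim\{M,\dots,2M-1\}$. Draw $u_1,\dots,u_t\sim\nu$ by rejection sampling, and set $D'=u_1\cup\dots\cup u_t$.
> 5. Estimate $q(D')$ to within $1/K$, and abort if the estimate is below $2/K$. Estimate $\mathbb E_{u\sim\nu}\Phi_{D'}(u)$ to within $1/200$, and abort if the estimate exceeds $3/200$.
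> 6. Choose $\theta$ uniformly from $[\frac1{400\kappa},\frac1{200\kappa}]$. Return the procedures described in Lemma 6.1 for the set $R=\{i:\Phi_{D'}(i)\le\theta\}$.

We choose sample sizes and a cutoff for rejection sampling so that an inaccurate estimate in Step 3 or 5, or a timeout, has total probability at most $\eta$. A trial then makes $\mathrm{poly}(1/\delta)$ calls. Below, $R^\circ$ is defined from $\nu$ as in Lemma 4.3.

### 6.2 Soundness

**Lemma 6.1.** *Except with probability $\delta^{100}$, a trial either aborts or yields a handle for $R$, and in the latter case:*

- *$R$ is $K^{-10}$-heavy;*
- *$|R\setminus R^\circ|\le20\kappa$;*
- *$|R|\ge\log|A|-8\kappa$.*

*Proof.* If the estimates are accurate and the trial does not abort, then $\nu$ and $D'$ satisfy conditions (a)–(c) of Lemma 4.3.

A fixed set that meets $R^\circ$ misses $D'$ with probability at most $(39/40)^M\le\eta^2/K$. By Markov's inequality, except with probability $\eta$ over $D'$,

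$$\Pr[\mathbf S\cap D'=\emptyset,\ \mathbf S\cap R^\circ\ne\emptyset]\le\eta/K.$$

Together with (b), this gives $\Phi_{D'}(R^\circ)\le\eta$, so Lemma 4.3 applies. Let $I$ be the set it defines. Since $\theta$ is independent of $D'$, we may assume that

$$|\Phi_{D'}(i)-\theta|\ge3\eta\quad\text{for all }i\in I.$$

This fails with probability at most $20\kappa\cdot6\eta\cdot400\kappa$. The exceptional probabilities sum to less than $\delta^{100}$.

**Heaviness.** We have $R^\circ\cup D'\subseteq R\subseteq R^\circ\cup I$, which gives both size bounds. Moreover, $\Phi_{D'}(R)\le\eta+20\kappa\theta\le0.2$, so

$$q(R)\ge0.8\,q(D')\ge0.8/K.\tag{6}$$

By (2), $c(R)\ge0.8K^{-9}$. Hence $R$ is $K^{-10}$-heavy.

**Subset.** Given $W$, partition $[n]$ randomly into $O(\kappa^2)$ blocks, so that with probability $0.9$ no block contains two elements of $I$. Estimate $\Phi_{D'}(W\cap X)$ to within $\eta$ for each block $X$. Answer yes if every estimate is at most $\theta$.

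If $W\subseteq R$ and the partition separates $I$, every true value is at most $\eta+(\theta-3\eta)$. If $W\not\subseteq R$, some true value is at least $\theta+3\eta$, by (3). A majority vote over $O(\log(1/\gamma))$ repetitions has error at most $\gamma$.

**Cover.** For $i\in R\setminus D'$ we have $q(R\setminus\{i\})\le q(D')$. By (2) and (6),

$$\Pr_{x,y\sim A}[i\in x+y\subseteq R]=\frac{2^{|R|}}{|A|}\Big(q(R)-\tfrac12q(R\setminus\{i\})\Big)\ge0.3K^{-9}.$$

Draw $k=\lceil4K^9\ln(2/\gamma)\rceil$ differences $x+y$, and run Subset on each with error $\gamma/(2k)$. Output the union of $D'$ and the accepted differences. This satisfies Definition 5.1. ∎

### 6.3 Completeness

**Lemma 6.2.** *Fix a $\delta$-heavy set $R^*$. With probability at least $\delta/10$, a trial yields a handle for a set $R$ with $|R\triangle R^*|\le1973\ell$.*

*Proof.* With probability at least $\delta/2$, the conclusions of Lemma 4.2 hold. Apply Lemma 3.4 to the weights $\Phi_D(i)$ for $i\in W^-$, with $\Lambda=8\ell$ and $\tau=1/24$. With probability at least $1/2$, every block $X$ then has $\Phi_D(W^-\cap X)\le1/8$. Condition on both events.

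By (3), the filter accepts any subset of $W^-$ and rejects any set not contained in $W^+$, each except with probability $\eta$. Its acceptance probability is thus at least $\delta^{37}/2\ge3/K$, so Step 3 passes. Also $\Pr_{u\sim\nu}[u\not\subseteq W^+]\le K^{-2}$. In particular, $R^\circ\subseteq W^+$.

For Step 5, imagine drawing $u_1,\dots,u_{2M}\sim\nu$, and let $D_t=u_1\cup\dots\cup u_t$. Except with probability $2M/K^2$, all these sets lie in $W^+$. In that case $q(D')\ge\delta^{25}\ge3/K$, and

$$\sum_{t=M}^{2M-1}\Phi_{D_t}(u_{t+1})\le\sum_{t=M}^{2M-1}\ln\frac{q(D_t)}{q(D_{t+1})}\le25\ell.$$

It follows that $\mathbb E_{D'}\mathbb E_u\Phi_{D'}(u)\le25\ell/M+2M/K^2\le1/1000$. By Markov's inequality, with probability at least $0.8$ we have both $q(D')\ge3/K$ and $\mathbb E_u\Phi_{D'}(u)\le1/100$. Then Step 5 passes.

So with probability at least $\delta/5-\delta^{100}\ge\delta/10$, the trial returns a set $R$ as in Lemma 6.1. It satisfies $|R\setminus R^*|\le26\ell+20\kappa=826\ell$. Also $|R^*|-|R|\le\ell+8\kappa=321\ell$. Hence $|R\triangle R^*|\le2\cdot826\ell+321\ell$. ∎

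*Proof of Theorem 4.* Apply Lemma 6.1 to every trial, and Lemma 6.2 to every member of the family in Lemma 3.3. A union bound finishes the proof. ∎

## 7 Estimating the distance to DNFs

We now prove Theorem 2. The algorithm uses $\mathrm{poly}(s/\varepsilon)$ subroutine calls. We run each with a sufficiently small inverse-polynomial error parameter and assume that all of them succeed.

### 7.1 Two subroutines

**Lemma 7.1.** *Given a handle for $R$, an explicit set $W$ and an integer $b$, we can compute $\min(|W\setminus R|,b)$ with failure probability $\gamma$, using $O(b^2\log(1/\gamma))$ calls to Subset.*

*Proof.* Partition $W$ randomly into $10b^2$ blocks, and count the blocks not contained in $R$. The count never exceeds $|W\setminus R|$. With probability $0.9$ it is at least $\min(|W\setminus R|,b)$. Repeat, take the maximum, and cap it at $b$. ∎

Given a handle for $R'$ as well, we can compute $\min(|R'\setminus R|,b)$ by taking $W$ to be the output of Cover for $R'$. This works because any $b$ fixed elements of $R'$ all appear in $W$ with high probability.

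**Lemma 7.2.** *Let $X$ be an explicit set with unknown weights $w_i\ge0$ of total at most $\Lambda$. Suppose we can estimate a function $\Psi$ satisfying $\max_{i\in W}w_i\le\Psi(W)\le\sum_{i\in W}w_i$ for all $W\subseteq X$. Given strings $x^1,\dots,x^r$, we can output the columns $(x^1_i,\dots,x^r_i)$ for $i\in J$, without their names, for some set $J$ with*

$$\{i:w_i\ge\tau\}\subseteq J\subseteq\{i:w_i\ge\tau/4\}.$$

*This uses $\mathrm{poly}(r,\Lambda,1/\tau,1/\gamma)$ estimates of accuracy $\tau/4$, and fails with probability at most $\gamma$.*

*Proof.* By Lemma 3.4, we can partition $X$ so that in each subset of a block, the total weight exceeds the maximum weight by at most $\tau/4$. Discard every block whose estimate of $\Psi$ is below $3\tau/4$. Split the surviving sets according to the bits of $x^1$, discard again, and continue through $x^r$.

A surviving set has total weight at least $\tau/2$. So at most $2\Lambda/\tau$ sets survive at any time, and each has maximum weight at least $\tau/4$. A coordinate of weight at least $\tau$ is never discarded, and it is the unique maximum of its set. At the end, every $x^t$ is constant on every surviving set. Let $J$ contain one coordinate of maximum weight from each. ∎

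### 7.2 The algorithm

Run Find-Directions. If the list is empty, then $g^*$ has no significant term, so $G^*\le\varepsilon$; we output the estimate $1$ and the empty DNF. Otherwise set

$$L_1=10mL,\qquad a=\Theta\big((L_1/\alpha)\log(sL_1)\big),\qquad k=s(a^2+1)L_1,\qquad\tau=\frac{\alpha^2}{4k}.$$

**Phase 1: Group the directions.** Join $R_j$ and $R_{j'}$ if $|R_j\setminus R_{j'}|\le4L$ or $|R_{j'}\setminus R_j|\le4L$. Let $\mathcal R$ contain one representative of each connected component.

**Phase 2: Enlarge the representatives.** Draw *anchors* $z_1,\dots,z_a\sim A$. For $R\in\mathcal R$, let $Y_R$ be the union of those differences $z_b+z_{b'}$ that have at most $L_1$ elements outside $R$. Put $R^+=R\cup Y_R$.

We can compute $|R^+\setminus R|\le a^2L_1$ by Lemma 7.1. We also get a handle for $R^+$. For Subset, note that $W\subseteq R^+$ exactly when $|(W\cup Y_R)\setminus R|=|Y_R\setminus R|$. For Cover, add $Y_R$ to the output for $R$.

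**Phase 3: Read the influential variables.** For each $R\in\mathcal R$, let $X$ be the output of Cover for $R^+$. Put $\rho=1-1/(2k)$, and for $W\subseteq X$ define

$$\Psi(W)=\mathbb E\big[\mathbf 1[\mathbf S\cap W\neq\emptyset]\,\rho^{|\mathbf S\cap X|}\big],\qquad w_i=\Psi(\{i\}).$$

We can estimate $\Psi(W)$, since it equals $\mathbb E_Z[q(Z)-q(Z\cup W)]$, where $Z$ contains each element of $X$ independently with probability $1-\rho$. Also $\sum_iw_i\le\max_t t\rho^t\le2k$. Draw fresh samples $x^1,\dots,x^r\sim A$, shared by all $R$, with $r=\mathrm{poly}(s/\varepsilon)$. Apply Lemma 7.2 to read them on a set $J_R\subseteq R^+$.

**Phase 4: Search.** A *candidate* $g$ is a list of at most $s$ terms, each of the form

$$(z_b+V_{R^+})\wedge(\text{a conjunction of literals on }J_R),\qquad R\in\mathcal R,\ b\in[a].$$

Let $g_R$ be the OR of its terms that use $R$, and define

$$\mathrm{vol}(g)=\sum_{R\in\mathcal R}\frac{|g_R|}{|A|},\qquad \mathrm{score}(g)=2\Pr_{x\sim A}[g(x)=1]-\mathrm{vol}(g).$$

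Estimate every score as in Lemma 7.3 below. Output one minus the largest estimate.

### 7.3 Analysis

Every candidate is an $s$-term DNF, so $\mathrm{score}(g)\le\mathrm{gain}(g)\le G^*$.

**Lemma 7.3.** *With probability $0.99$ and $\mathrm{poly}(s/\varepsilon)$ calls, we can simultaneously estimate, for all candidates $g$, the probability $\Pr_{x\sim A}[g(x)=1]$ to within $\pm\varepsilon$ and $\mathrm{vol}(g)$ to within a factor $1\pm\varepsilon$.*

*Proof.* We can evaluate every candidate on every $x^t$. Subset decides whether $x^t\in z_b+V_{R^+}$, and Phase 3 provides the bits on $J_R$. Each $J_R$ lies in the set $\{i:w_i\ge\tau/4\}$, which has size at most $8k/\tau$ and is fixed before the $x^t$ are drawn. All candidates therefore lie in a fixed family of size at most $(1+ma3^{8k/\tau})^s$. Hoeffding's inequality and a union bound give the first claim.

Two cosets of $V_{R^+}$ are equal or disjoint, and Subset tells us which. On each coset, $g_R$ is a known function of the variables in $J_R$. So we know $|g_R|/2^{|R^+|}$ exactly. It remains to estimate

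$$\frac{2^{|R^+|}}{|A|}=2^{|R^+\setminus R|}\,\frac{c(R)}{q(R)}.$$

Both $c(R)$ and $q(R)$ are at least $\delta^{400}$, so additive estimates suffice. We estimate $c(R)$ by running Subset on differences of samples. For $q(R)$, let $\tilde R\subseteq R$ be the output of Cover. Then $q(\tilde R)-q(R)$ is the probability that $\mathbf S$ meets $R$ but misses $\tilde R$. Its expectation is at most the error parameter of Cover, so it is enough to estimate $q(\tilde R)$. ∎

**Lemma 7.4.** *With probability at least $0.98$, some candidate has score at least $G^*-5\varepsilon$.*

*Proof.* We turn $g^*$ into a candidate in three steps.

**Assigning terms.** For each significant term $T$, choose an $R_j$ within $L$ coordinates of its direction $P$. Assign $T$ to the representative $R$ of the component of $R_j$. Listed sets differ in size by at most $2L$, so adjacent ones differ in at most $10L$ coordinates. Hence $|P\triangle R|\le L_1$.

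Suppose terms with directions $P,P'$ are assigned to different representatives, through $R_j$ and $R_{j'}$. These two sets are not adjacent, so

$$|P\cap P'|\le|R_j\cap R_{j'}|+2L\le\log|A|-L.$$

Consequently,

$$\text{any translates of these two terms share at most }\delta|A|\text{ points.}\tag{7}$$

**Trimming terms.** Let $T$, with direction $P$, be assigned to $R$. Consider the sets $\{x\in A\cap T:x_i=b\}$, for $i\in P\setminus R$ and $b\in\{0,1\}$, that have size at least $\alpha|A|/L_1$. With probability $0.99$, for every $T$, the anchors hit all these sets and also hit $T$.

Choose an anchor $z\in T$ and replace $T$ by $T\cap(z+V_{R^+})$. Any two anchors in $T$ agree outside $R^+$. A removed point therefore has, at some $i\in P\setminus R$, a value taken by no anchor in $T$. So at most $\alpha|A|$ points of $A$ are removed from $T$.

Delete the insignificant terms, and call the resulting DNF $g$. Then $g\subseteq g^*$ and $\mathrm{gain}(g)\ge G^*-2\varepsilon$. Let $g_R$ be the OR of the trimmed terms assigned to $R$. Each of them is a coset $z+V_{R^+}$ conjoined with literals on $R^+\setminus P$. Altogether these literals involve a set $I_R\subseteq R^+$ of at most $k$ variables.

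**Removing uninfluential variables.** For $i\in R^+$, let

$$w_i^*=\Pr[i\in\mathbf S,\ |\mathbf S\cap R^+|\le k].$$

These numbers sum to at most $k$, so at most $k/(2\tau)$ of them are at least $2\tau$. With probability $0.99$, for every $R$, all such coordinates lie in the set $X$ of Phase 3. They then satisfy $w_i\ge\rho^kw_i^*\ge\tau$, so they belong to $J_R$.

Independently for each $R$, substitute uniform random constants for the variables of $I_R\setminus J_R$ in the terms of $g_R$. The result is a random candidate $g'$. We have $\mathbb E|g'_R|=|g_R|$.

The function $\mathbb E g'_R$ is obtained from $g_R$ by deleting the characters that meet $I_R\setminus J_R$. Every character of $g_R$ has at most $k$ elements in $R^+$. By Cauchy–Schwarz,

$$\frac{\big|\,\mathbb E|A\cap g'_R|-|A\cap g_R|\,\big|}{2^n}\le\Big(\frac{|g_R|}{2^n}\Big)^{1/2}\Big(\mu\sum_{i\in I_R\setminus J_R}w_i^*\Big)^{1/2}\le\sqrt{2\mu}\,\sqrt{2k\tau\mu}=\alpha\mu.$$

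The expectation of a substituted term is an average of translates of that term. By independence and (7), two substituted terms with different representatives have expected intersection at most $\delta|A|$. At most $s$ representatives are used, so Bonferroni's inequality gives

$$\mathbb E|A\cap g'|\ge|A\cap g|-s\alpha|A|-\tfrac12s^2\delta|A|,\qquad\sum_R|g_R|\le|g|+\tfrac12s^2\delta|A|.$$

Since $s\alpha=\varepsilon$ and $s^2\delta=\varepsilon^2/4$, we get $\mathbb E\,\mathrm{score}(g')\ge\mathrm{gain}(g)-3\varepsilon$. ∎

*Proof of Theorem 2.* The empty candidate has score zero. So the candidate with the best true score has volume at most $2$, and its estimated score is at least $G^*-9\varepsilon$.

The candidate with the best estimated score has estimated volume at most $2$, and hence true volume at most $4$. Its estimate therefore exceeds its score by at most $6\varepsilon$. So the largest estimate lies in $[G^*-9\varepsilon,\,G^*+6\varepsilon]$, and the candidate attaining it has gain at least $G^*-15\varepsilon$. Every phase uses $\mathrm{poly}(s/\varepsilon)$ calls.

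To output this candidate explicitly, recover the sets $R^+$ as in Lemma 5.2. In Phase 3, also pass to Lemma 7.2 the $\lceil\log n\rceil$ strings whose $i$-th column is the binary expansion of $i-1$. They reveal the names of the variables in $J_R$. ∎

## 8 Agnostic learning

We use the following result, which is Theorem 1.1 of [Ghe26] with the conventions of Sections 1.1 and 1.3 of that paper.

**Theorem 8.1 ([Ghe26]).** *Suppose each query at $x\in\{0,1\}^n$ returns an independent $\pm1$ label from an arbitrary distribution depending on $x$. There is an algorithm making nonadaptive queries that, with probability $1-\xi$, outputs a circuit whose error under the uniform distribution is at most $\varepsilon$ above that of the best $s$-term DNF. Its running time and circuit size are at most (1) times $\mathrm{poly}(\log(1/\xi))$.*

### 8.1 Reconstruction on one cube

The next lemma has two error parameters. The learner's accuracy depends only on the multiplicative one, $\gamma$.

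**Lemma 8.2.** *Let $\gamma\le1/5$ and $0<\beta<1$. There is a randomized procedure that makes nonadaptive queries to $v:\{0,1\}^d\to[0,1]$ and outputs a circuit $u:\{0,1\}^d\to[0,1]$ such that, for every $S$-term DNF $g$,*

$$\mathbb E[u]\le\mathbb E[v]+2\beta,\qquad\mathbb E[(u-g)^2]\le\mathbb E[(v-g)^2]+4\gamma\,\mathbb E[v+g]+2\beta.$$

*The expectations are over a uniform input and the coins of the procedure. Its cost is polynomial in $d$, $1/\beta$, $1/\gamma$ and the cost of Theorem 8.1 for $\lceil1/\beta\rceil d$ variables, $\lceil1/\beta\rceil S$ terms and excess error $\gamma^2/400$.*

*Proof.* Let $\zeta=\gamma\beta/30$. Start with $u=0$, and always write $r=v-u$. In each round, form a list of test functions. It contains $1$, $-1$, $-u$, and the following functions for each $M\le\lceil1/\beta\rceil$.

On $(\{0,1\}^d)^M$, let $\sigma=\sum_{i=1}^Mr(x^i)$. Let $Y$ be a $\pm1$ label whose mean is $\sigma$ clipped to $[-1,1]$. Run Theorem 8.1 on $Y$, for $MS$ terms, to get a $\pm1$-valued hypothesis $H$. Add $\mathrm{poly}(1/\zeta)$ random restrictions of $H$ to the list. Each keeps one random argument $x^i$ free and fixes the others uniformly.

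Estimate $\mathbb E[r\phi]$ to within $\zeta$ for every test $\phi$. If some estimate is at least $2\zeta$, replace $u$ by $u+\zeta\phi$, clipped to $[0,1]$. Otherwise stop. An update decreases $\mathbb E[r^2]$ by at least $\zeta^2$, so we can cap the number of rounds at $\zeta^{-2}+1$. The queries for all rounds can be drawn in advance. We choose confidence parameters so that, for a fixed $g$, all randomized steps succeed except with probability $\beta$.

On stopping, every test has $\mathbb E[r\phi]\le3\zeta$. In particular $|\mathbb E r|\le3\zeta$ and $\mathbb E[ru]\ge-3\zeta$. Let $p=\mathbb E|r|+\mathbb E g+\beta$. We claim that $\mathbb E[rg]\le\gamma p$.

Suppose not. Take $M=\lceil\gamma/(100p)\rceil$, and put $\Delta=M(M-1)p^2\le M\gamma p/100$. Clipping changes $\sigma$ by at most $\sum_{i<j}|r(x^i)r(x^j)|$, whose mean is at most $\Delta/2$. The $MS$-term DNF $G=\bigvee_ig(x^i)$ satisfies $|G-g(x^i)|\le\sum_{j\ne i}g(x^j)$, so $\mathbb E[\sigma G]\ge M\gamma p-\Delta$. Also $|\mathbb E\sigma|\le M\gamma p/10$. Together these give

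$$\mathbb E[Y(2G-1)]\ge1.8\,M\gamma p.$$

The learner loses at most $\gamma^2/200\le M\gamma p/2$ in correlation. Hence $\mathbb E[\sigma H]\ge M\gamma p$. A random restriction $\phi$ of $H$ therefore has expected correlation at least $\gamma p$ with $r$. With probability at least $\gamma\beta/2$, its correlation is at least $\gamma\beta/2>3\zeta$. So the list contains such a test, a contradiction.

We now have $\mathbb E u\le\mathbb E v+3\zeta$, and so $p\le2\mathbb E v+\mathbb E g+2\beta$. Expanding $v-g=r+(u-g)$ gives

$$\mathbb E[(u-g)^2]\le\mathbb E[(v-g)^2]+6\zeta+2\gamma p\le\mathbb E[(v-g)^2]+4\gamma\,\mathbb E[v+g]+\beta.$$

The failure event adds at most $\beta$ to each bound. ∎

### 8.2 Reconstruction on overlapping subcubes

Take $\mathcal K$, $U$ and $B$ from Lemma 5.2, and let $g=g^*\wedge U$. This is a DNF with at most $sB$ terms. It satisfies $|g|\le2|A|$ and $\mathrm{gain}(g)\ge G^*-2\varepsilon$. From now on, norms and inner products are *sums* over $\{0,1\}^n$.

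**Lemma 8.3.** *Let $\gamma=\varepsilon^5$. With probability $0.99$ we can set up a random operator $\mathcal H$ such that, for every $v:\{0,1\}^n\to[0,1]$, the function $\mathcal Hv$ is $[0,1]$-valued, is supported on $U$, and satisfies*

$$\mathbb E\|\mathcal Hv\|_1\le\|v\|_1+2\gamma|A|,\qquad\mathbb E\|\mathcal Hv-g\|_2^2\le\|v-g\|_2^2+8\gamma\|v\|_1+21\gamma|A|.$$

*A circuit for $\mathcal Hv$ can be built from queries to $v$ within the time bound (1).*

*Proof.* Choose $L_2=O(\log(B/\gamma))$ so that $B^32^{-L_2/4}\le\gamma$ and $2B^2e^{-L_2/8}\le0.01$. For $C,C'\in\mathcal K$ with directions $R,R'$, say that $C'$ is *close to* $C$ if $|R'\setminus R|\le L_2$. Let $\hat C$ be the union of all cosets of $V_R$ that meet a subcube close to $C$. There are at most $B2^{L_2}$ such cosets.

Split $[n]$ randomly into two blocks $X_1,X_2$. By Hoeffding's inequality, with probability $0.99$ the following holds: whenever $C'$ is not close to $C$, the set $R'\setminus R$ has at least $L_2/4$ elements in each block. Fix such a split.

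**One block.** Let $X\in\{X_1,X_2\}$. An *$X$-line* is obtained by fixing all coordinates outside $X$. For a line that meets $U$, let $C$ be the first subcube of $\mathcal K$ that meets it. The *window* of the line consists of its points whose $X$-part lies in the projection of $\hat C$ onto $X$. Lines that miss $U$ have empty windows.

A subcube $C$ with direction $R$ meets $2^{|R\setminus X|}$ lines, and a window it defines has at most $B2^{L_2}2^{|R\cap X|}$ points. So the windows have total size at most $B^32^{L_2}|A|$.

Suppose $x\in C'$ lies outside the window of its line. Then $C'$ is not close to the first subcube $C$ meeting that line. Moreover, $x$ agrees with $C$ on at least $L_2/4$ coordinates outside $X$ that are fixed in $C$ and free in $C'$. Summing over pairs $(C,C')$, at most $B^32^{-L_2/4}|A|\le\gamma|A|$ points of $U$ lie outside the windows.

Each window is a disjoint union of *parallel* subcubes. Index them by extra bits, and pad their number to a power of two with dummy subcubes on which $v$ and $g$ are zero. The window becomes a Boolean cube of at most twice its size. On this cube, $g$ is a DNF with at most $sB^22^{L_2}$ terms.

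Apply Lemma 8.2 in every window, with $\beta=\gamma/(4B^32^{L_2})$. Use the same coins for all lines that have the same $C$. Let $\mathcal H_Xv$ be the resulting function, set to zero outside the windows. Summing over lines gives

$$\mathbb E\|\mathcal H_Xv\|_1\le\|v\|_1+\gamma|A|,\qquad\mathbb E\|\mathcal H_Xv-g\|_2^2\le\|v-g\|_2^2+4\gamma\|v\|_1+10\gamma|A|.$$

**Both blocks.** Set $\mathcal Hv=\mathbf 1_U\cdot\mathcal H_{X_2}\mathcal H_{X_1}v$, with independent coins for the two blocks. Since $g\subseteq U$, multiplying by $\mathbf 1_U$ does not increase the distance to $g$. The stated inequalities follow.

Fix the coins. The queries of Lemma 8.2 are nonadaptive, so the $X_i$-parts of the queries on all $X_i$-lines come from a single list $Q_i$, the union of one list for each $C$. To evaluate $\mathcal Hv(x)$, we need $\mathcal H_{X_1}v$ only at the points $(x_{X_1},w)$ with $w\in Q_2$. These values in turn depend only on $v$ restricted to $Q_1\times Q_2$. The circuit stores this table and reruns the procedures.

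The learner is run with $\mathrm{poly}(s/\varepsilon)$ terms and excess error $\mathrm{poly}(\varepsilon)$. So all costs are bounded by (1). ∎

### 8.3 Proof of Theorem 3

Assume $1/\varepsilon$ is an integer. Let $\eta=\varepsilon^3$, $T=\varepsilon^{-4}$ and $v_0=0$. For $0\le t<T$, define

$$y_t=f-(1-f)\,\mathbf 1[v_t\ge\varepsilon],\qquad v_{t+1}=\mathcal H\big(\mathrm{clip}_{[0,1]}(v_t+\eta y_t)\big),$$

using fresh coins for $\mathcal H$ each time. The circuit for $v_{t+1}$ stores only a table of values, so circuit sizes do not grow with $t$.

Each round adds at most $(\eta+2\gamma)|A|\le2\eta|A|$ to the expected $1$-norm. So every $v_t$, and every input to $\mathcal H$, has expected $1$-norm at most $2|A|/\varepsilon$. It follows that $\mathbb E\|y_t\|_2^2\le3|A|/\varepsilon^2$. Clipping does not increase the distance to $g$, so Lemma 8.3 gives

$$\mathbb E\|v_{t+1}-g\|_2^2\le\mathbb E\|v_t-g\|_2^2-2\eta\,\mathbb E\langle y_t,g-v_t\rangle+30\varepsilon^4|A|.$$

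Summing over $t$ and using $\|g\|_2^2\le2|A|$, we get

$$\frac1T\sum_{t<T}\mathbb E\langle y_t,g-v_t\rangle\le16\varepsilon|A|.\tag{8}$$

Choose $t<T$ and $\theta\in[0,1]$ uniformly, and let $h=\mathbf 1[v_t\ge\max(\theta,\varepsilon)]$. Since $y_t\ge2f-1$, we have $\langle y_t,g\rangle\ge|A|\,\mathrm{gain}(g)$. Since $\mathbb E_\theta h=v_t\mathbf 1[v_t\ge\varepsilon]$, we have $\langle y_t,v_t\rangle\le|A|(\mathbb E_\theta\,\mathrm{gain}(h)+\varepsilon)$. Therefore (8) gives

$$\mathbb E\,\mathrm{gain}(h)\ge\mathrm{gain}(g)-17\varepsilon\ge G^*-19\varepsilon.$$

Gains never exceed one, so $\mathrm{gain}(h)\ge G^*-20\varepsilon$ with probability $\Omega(\varepsilon)$. Generate $O(1/\varepsilon)$ independent hypotheses in this way, so that one of them is this good with probability $0.99$.

Each hypothesis is supported on $U$, and hence

$$\mathrm{gain}(h)=\frac{|U|}{|A|}\,\mathbb E_{x\sim U}[(2f(x)-1)h(x)].$$

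The factor $|U|/|A|\le B^2$ is the same for all of them. Sample from $U$ by the Karp–Luby method, estimate each expectation to within $\varepsilon/B^2$, and output the best hypothesis. With probability at least $0.9$ overall, its gain is at least $G^*-22\varepsilon$. ∎
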